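\documentclass{article}
\usepackage{amsmath,amssymb}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\Gm{\mathbb G_m}
\def\Qlbar{\overline{\Q}_\ell}
\def\eps{\varepsilon}
\def\tors{\mathrm{tors}}
\def\ord{\mathrm{ord}}
\def\vol{\mathrm{vol}}
\def\SL{\mathrm{SL}}
\def\im{\mathrm{Im}\,}
\def\dia#1{\langle #1\rangle}
\def\Rem{\medskip\noindent{\bf Remark}. }
\def\Cau{\medskip\noindent{\bf Caution}. }
\def\Exa{\medskip\noindent{\bf Example}. }
\def\Proof{\noindent{\bf Proof}. }
\def\qed{$\square$\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{df}{Definition}

\begin{document}
\title{Torsion Points on Elliptic Curves over Fields of Small Local Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
If the local degrees of a number field of degree $d$ are bounded at one
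prime, we show that an elliptic curve over it has at most
$O((\log d)^{2+\eps})$ rational torsion points, and that the exponent cannot
be taken below $1$. This answers a question of Hindry and Silverman for such
fields, which include the multiquadratic and the totally $\ell$-adic fields.
\end{abstract}

\section{Definitions and Results}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$.
Following work of Mazur \cite{Mazur} and Kamienny \cite{Kamienny}, Merel
\cite{Merel} bounded the order of $E(K)_\tors$ in terms of $d$ alone. (For a
recent second proof in the case of prime order, see \cite{Yap}.) The bounds
in the literature are at least exponential in $d$. Hindry and Silverman
\cite{HS} asked whether one always has
$$\#E(K)_\tors = O(d\log\log d),$$
and they obtained $O(d\log d)$ when $j(E)$ is integral. Clark and Pollack
\cite{CP} answered the question for curves with complex multiplication.
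These results restrict the curve and allow any field. Here we allow any
curve, and ask instead that the local degrees of $K$ at one prime be
bounded. For such fields the answer is yes, and the torsion is in fact
bounded by a power of $\log d$.

\begin{df}
Let $\ell$ be a prime and $F\subset\Qlbar$ a finite extension of $\Q_\ell$.
A number field $K$ is \emph{$F$-split} if every embedding $K\to\Qlbar$ has
image in $F$. A $\Q_\ell$-split field is called \emph{totally $\ell$-adic}.
\end{df}

\begin{lemma}
Fix $n$. For each of the following classes there is a single $F$ such that
all fields in the class are $F$-split.
\begin{enumerate}
\item Fields with $[K_v:\Q_\ell]\le n$ for all $v$ above a given prime $\ell$.
\item Subfields of composita of any number of fields of degree at most $n$.
\item Galois extensions of $\Q$ whose group has exponent at most $n$.
\end{enumerate}
\end{lemma}
\Proof For $1$ and $2$, take the compositum of the finitely many extensions
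of $\Q_\ell$ of degree at most $n$. For $3$, choose $\ell>n$. The
decomposition groups at $\ell$ are tame, hence metacyclic, hence of order at
most $n^2$, and $1$ applies. \qed

When $E$ fails to have split multiplicative reduction at some $v|\ell$, its
torsion can be bounded locally (Lemma \ref{local} below, or \cite{CX}). The
difficulty lies with the remaining curves. The best explicit bound for points
of prime power order that applies to them is due to Parent \cite{Parent}.

\begin{theorem}[Parent]
If $E(K)$ has a point of order $p^n$, with $p\ge5$ prime, then
$p^n\le 65(3^d-1)(2d)^6$.
\end{theorem}

\Rem The factor $3^d-1$ comes from the residue fields of $K$ above $3$. When
these are bounded, Parent's argument gives $O(d^6)$ for each prime power
separately. The sixth power comes from a linear independence statement for
Hecke operators modulo a prime. In characteristic zero and prime level,
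VanderKam \cite{VdK} proved independence with exponent $2+\eps$.

\medskip

Our main theorem replaces these powers of $d$ by a power of $\log d$, and
applies to the whole torsion subgroup. Throughout, $C_\eps$ denotes an
effective constant depending only on $\eps>0$.

\begin{theorem}\label{main}
Let $F/\Q_\ell$ have ramification index $e$ and residue field $\F_q$. For
every $F$-split field $K$ of degree $d$ and every elliptic curve $E/K$,
$$\#E(K)_\tors\le C_\eps\, q^5e^7\,(\log 2d)^{2+\eps}.$$
\end{theorem}

\Exa Let $K=\Q(\sqrt{a_1},\dots,\sqrt{a_r})$, where the $a_i$ are arbitrary
integers. Taking $F=\Q_3(\sqrt{-1},\sqrt3)$, we find that an elliptic curve
over $K$ has $O(r^{2+\eps})$ rational torsion points, although $d$ may
be $2^r$.

\medskip

If only the residue fields are bounded, we still get the exponent of Hindry
and Silverman away from $\ell$.

\begin{theorem}\label{ramified}
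Suppose that every residue field of $K$ above $\ell$ embeds in $\F_q$. Then
the prime-to-$\ell$ part of $E(K)_\tors$ has order at most
$C_\eps\,q^2d^{1+\eps}$.
\end{theorem}

In the other direction, the exponent in Theorem \ref{main} cannot be lowered
below $1$, whatever $F$ may be.

\begin{theorem}\label{lower}
Let $p\ge17$ and $\ell\ne p$ be primes. There is a totally $\ell$-adic field
of degree at most $\ell^{2p}$ over which some elliptic curve has a rational
point of order $p$.
\end{theorem}

\Cau In Theorem \ref{main} it is not enough to control one place above
$\ell$. If $E/\Q$ is a Tate curve over $\Q_\ell$ whose parameter is an $N$-th
power, then $E$ has a point of order $N$ over a subfield of $\Q_\ell$ of
degree at most $N^2$.

\medskip

As in the work of Kamienny and Merel, a large torsion group gives a point of
$X_1(N)$ whose conjugates are $\ell$-adically near cusps, and its trace to a
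quotient of rank zero gives relations among the power sums of the Tate
parameters. The usual formal immersion argument needs $d$ such relations. We
need only $O(\log d)$, because these already force the \emph{number} of
parameters of least valuation to be divisible by a power of $\ell$ exceeding
$d$. This counting device is the one used by Arkhipov and Karatsuba \cite{AK}
to construct forms in many variables without $\ell$-adic zeros. The relations
come from an independence theorem modulo $\ell$ at arbitrary level, which we
prove in Section $2$ using Selberg's eigenvalue bound. We do not settle the
question of Hindry and Silverman for arbitrary number fields, since over a
large residue field a torsion point need not force bad reduction. Nor do we
determine the best exponent in Theorem \ref{main}, which lies between $1$
and $2$.

\medskip

For $N\ge5$, let $X/\Q$ be the model of $X_1(N)$ that classifies pairs
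$(E,\mu_N\hookrightarrow E)$. It has a smooth model over $\Z$, the cusp
$\infty$ is rational, and the rational differentials are the cusp forms with
rational Fourier coefficients (\cite{DI}, \S\S 9.3, 12.3). The group
$\Delta=(\Z/N\Z)^*/\pm1$ acts on $X$ over $\Q$ by the diamond operators
$\dia a$. For $t\in\Qlbar$ with $0<|t|<1$, write $x(t)$ for the point
$(\Gm/t^\Z,\mu_N)$. The point $\dia a x(t)$ determines both $a$ and $t$.

\begin{df}
A point $x\in X(K)$ is \emph{cuspidal at $\ell$} if its images under the $d$
embeddings $\iota_i:K\to\Qlbar$ have the form $\dia{a_i}x(t_i)$, with
$a_i\in\Delta$ and $t_i$ in the closure of $\iota_i(K)$.
\end{df}

\begin{lemma}\label{local}
Let $v|\ell$ have ramification index at most $e$ and norm at most $q$.
Suppose that $E$ does not have split multiplicative reduction at $v$. Then
$\#E(K)_\tors\le 40qe^2$, and the prime-to-$\ell$ part has order at most
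$10q$.
\end{lemma}
\Proof In the filtration $E(K_v)\supseteq E_0\supseteq E_1$, the quotients
have orders at most $4$ and $2q+1$ (\cite{AEC}, VII.6.1, VII.2.1). A non-zero
torsion point of $E_1$ has order $\ell^a$ with $\ell^a-\ell^{a-1}\le e$
(\cite{AEC}, IV.3.2, IV.6.1). Thus $\ell^a\le 2e$, and $E_1$ has at most
$4e^2$ torsion points. \qed

\begin{lemma}\label{point}
Suppose that $E$ has split multiplicative reduction at every $v|\ell$. Let
$G\subseteq E(K)$ be a finite subgroup, and let $w\ge 1$ kill
$G_v=G\cap E_0(K_v)$ for every $v|\ell$. Put $N=\#(G/G[w])$, so that
$\#G\le w^2N$. If $N\ge5$, then $X(K)$ has a point which is cuspidal
at $\ell$.
\end{lemma}
\Proof Write $E(K_v)$ as a quotient of $K_v^*$ by Tate's theorem. Then $G_v$
is a group $\mu_m$ of roots of unity in $K_v$. Let $\Lambda'\subseteq\Lambda$
be the inverse images of $G[w]\subseteq G$ in $K_v^*$. Both are finitely
generated of rank one, with torsion subgroup $\mu_m$. Hence $\Lambda^m=t^\Z$
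and $(\Lambda')^m=t^{N\Z}$ for some $t\in K_v$ with $0<|t|<1$. The map
$z\mapsto z^m$ identifies the isogeny $E/G[w]\to E/G$ with the projection
$\Gm/t^{N\Z}\to\Gm/t^\Z$.

The kernel of this isogeny is therefore $\Z/N\Z$, and the kernel of its dual
is isomorphic to $\mu_N$ over $K$. This makes $E/G$ a point of $X(K)$. At $v$
the dual isogeny is $z\mapsto z^N$, with kernel $\mu_N\subset\Gm/t^\Z$, so the
point is cuspidal at $\ell$. \qed

\section{Independence of the $T_n\xi$}

Let $\{\alpha,\beta\}\in H_1(X,\mathrm{cusps};\Z)$ be the class of the
geodesic from $\alpha$ to $\beta$. The operator $\dia a$ is induced by any
matrix in $\Gamma_0(N)$ with lower right entry $\pm a$ modulo $N$, and
\begin{equation}\label{hecke}
T_n\{0,\infty\}=\sum_{\substack{jk=n\\ (j,N)=1}}\dia j
\sum_{0\le b<k}\{b/k,\infty\}.
\end{equation}
Let $s$ be the least prime not dividing $N$, so that $s=O(\log N)$. On cusps
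one has $T_s(0)=(1+s\dia s)(0)$ and $T_s(\infty)=(s+\dia s)(\infty)$. Hence
$$\xi=(T_s-1-s\dia s)(T_s-s-\dia s)\{0,\infty\}$$
lies in $H_1(X,\Z)$. It is a Hecke translate of Merel's winding element; this
way of removing the boundary is Oesterl\'e's (see \cite{Parent}). The next
lemma is the standard input to Kamienny's criterion, in the form for $X_1(N)$
that goes back to \cite{Parent2}.

\begin{lemma}\label{relation}
If $x\in X(K)$ is cuspidal at $\ell$, then in $H_1(X,\Qlbar)$ we have
$$\sum_{i=1}^d\sum_{n\ge1}\frac{t_i^n}{n}\,\dia{a_i}T_n\xi=0.$$
\end{lemma}
\Proof Let $\theta:H_1(X,\Z)\to\Z$ be a homomorphism. By the duality between
cusp forms and the Hecke algebra $\mathbb T$, there is a form
$f\in S_2(\Gamma_1(N))$ such that $Tf$ has first coefficient $\theta(T\xi)$
for all $T\in\mathbb T$. The $n$-th coefficient of $\dia af$ is then
$\theta(\dia aT_n\xi)$.

The newforms $g$ of level dividing $N$ with $L(g,1)=0$ form a Galois stable
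set \cite{Shimura}. Let $\pi\in\mathbb T\otimes\Q$ be the idempotent cutting
out the span of the corresponding forms $g(mz)$. All these have integral zero
along $\{0,\infty\}$. So $\pi\xi=0$, and hence $\pi f=0$. The differential
$\omega$ attached to $f$ therefore comes from a quotient of the Jacobian $J$
isogenous to a product of varieties $A_g$ with $L(A_g,1)\ne0$. By Kato's
theorem (\cite{Kato}, Corollary 14.3), each such $A_g(\Q)$ is finite. Thus
the $\ell$-adic logarithm $\log_\omega$ vanishes on $J(\Q)$.

The map $y\mapsto\dia a(y-\infty)$ takes the formal neighbourhood of $\infty$
into the formal group of the N\'eron model of $J$. There $\log_\omega$ is
computed by formal integration, so
$$\log_\omega\bigl(\dia ax(t)-\dia a\infty\bigr)
=\sum_{n\ge1}\theta(\dia aT_n\xi)\,t^n/n.$$
The divisor $\sum_i(\iota_ix-\dia{a_i}\infty)$ is defined over $\Q$. Hence
$\theta$ kills the sum in the statement, and $\theta$ was arbitrary. \qed

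Fix $0<\eps<1/2$. Call a family $(m_a)_{a\in\Delta}$ of non-negative integers
\emph{$\eps$-short} if
$$\text{either}\quad\text{(i)}\ \max_a m_a\le N^{1/2-\eps},
\qquad\text{or}\quad\text{(ii)}\ \sum_a m_a\le N^{1-\eps}.$$
Let $\Sigma_k$ be the sum of the $\{b/k,\infty\}$ with $0\le b<k$ and
$(b,k)=1$.

\begin{theorem}\label{symbols}
Let $N$ be large in terms of $\eps$, and let $(m_a)$ be $\eps$-short. For
every prime $\ell$, the elements $\dia a\Sigma_k$ with $a\in\Delta$ and
$1\le k\le m_a$ are linearly independent in $H_1(X,\mathrm{cusps};\F_\ell)$.
\end{theorem}
\Proof We shall see that a relation would cut the modular curve into two
large pieces along a short boundary. Implied constants depend at most on
$\eps$.

Suppose that $\sum c_{a,k}\dia a\Sigma_k=0$, and let $n$ be the largest $k$
that occurs with a non-zero coefficient. After applying a diamond operator
and decreasing the $m_a$, we may assume that $c_{1,n}\ne0$ and that
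$m_a\le n$ for all $a$. Under either hypothesis,
$$n\le N^{1-\eps},\qquad \sum_a m_a^2\le N^{2-2\eps}.$$

\medskip\noindent\emph{Step 1: A locally constant function.}
Let $L_{b/k}$ be the vertical line from $b/k$ to $\infty$ in the upper half
plane. Our relation lifts to the locally finite family of oriented geodesics
$\gamma L_{b/k}$, with weights $c_{D,k}$, where
$$\gamma=\begin{pmatrix}A&B\\C&D\end{pmatrix}\in\Gamma_0(N)/\pm1,\qquad
k\le m_D,\quad 0\le b<k,\quad (b,k)=1.$$
For $z$ off these geodesics, let $\psi(z)\in\F_\ell$ be the weighted, signed
number of crossings on a path from a fixed base point to $z$. A path between
two $\Gamma_1(N)$-equivalent points gives a loop in the open modular curve
$Y$, and a loop has intersection number zero with a relative cycle that is
homologous to zero. So $\psi$ is $\Gamma_1(N)$-invariant.

If $C=0$, the geodesic is a vertical line over a fraction of denominator at
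most $n$. If $C\ne0$, then $|C|\ge N>k$, so $\gamma(b/k)=u/v$ is finite and
the geodesic is a semicircle of diameter $k/|Cv|<1$. Thus above height $1$
the function $\psi$ is constant on vertical strips, and it jumps by
$\pm c_{1,n}$ across each $L_{b/n}$.

\medskip\noindent\emph{Step 2: Most vertical rays miss the semicircles.}
Put
$$Q=N^{\eps/2},\qquad y_0=N^{-14},\qquad \lambda=1/(4n^2).$$
Call $x\in\R/\Z$ \emph{blocked} if the ray $x+i[y_0,\infty)$ meets one of the
semicircles. Consider a point $\gamma(b/k+iy)$ on a semicircle. If
$y\le 1/(k^2Q)$, it lies in an $\SL_2(\Z)$-translate of $\{\im z\ge Q\}$,
namely the disc of diameter $1/(Qv^2)$ tangent to $\R$ at $u/v$. Otherwise it
lies in the disc of diameter $Qk^2/C^2$ tangent to $\R$ at $A/C$. The ray
meets only discs of diameter at least $y_0$. Writing $m(A)$ for $m_{A^{-1}}$,
we see that a blocked $x$ satisfies one of
\begin{align*}
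&\text{(A)} & |x-u/v|&\le 1/(Qv^2), & (u,v)&=1, & 1&\le v\le N^7;\\
&\text{(B)} & |x-A/(Nc)|&\le Q\,m(A)^2/(Nc)^2, & (A,Nc)&=1, & 1&\le c\le N^7.
\end{align*}

For $b\in(\Z/n\Z)^*$, let $I_b^\pm=b/n\pm[\lambda,2\lambda]$, and let $I$ be
the union of these intervals. No fraction of denominator at most $n$, other
than $b/n$, is within $2\lambda$ of $b/n$.

Let $P$ be a coset of $\frac1v\Z/\Z$ in $\R/\Z$, let $g=(n,v)$, and let
$\delta>0$. As $z$ runs over $P$ and $b$ over $\Z/n\Z$, the difference $z-b/n$
runs $g$ times over a coset of $\frac g{nv}\Z/\Z$. So at most
$2nv(2\lambda+\delta)+g$ pairs have $|z-b/n|\le2\lambda+\delta$. For each pair,
the points of $I_b^+\cup I_b^-$ within $\delta$ of $z$ have measure at most
$2\min(\lambda,\delta)$. The part of $I$ within $\delta$ of $P$ therefore has
measure at most
\begin{equation}\label{count}
12\,nv\lambda\delta+2g\sqrt{\lambda\delta}.
\end{equation}
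If $P=\frac1v\Z/\Z$ and we omit the pairs with $z=b/n$, the second term may
be dropped.

In (A), the equality $u/v=b/n$ forces $v=n$. Then $\delta<\lambda$, and the
pair contributes nothing. Summing the first term of (\ref{count}) over $v$,
we find that (A) covers a part of $I$ of measure $O(n\lambda Q^{-1}\log N)$.

For (B) under hypothesis (i), take $P=\frac1{Nc}\Z/\Z$ and
$\delta=Qn^2/(Nc)^2$. Since $A/(Nc)\ne b/n$, the sum over $c$ is
$O(n\lambda\,Qn^2N^{-1}\log N)$.

For (B) under hypothesis (ii), treat each class $A$ modulo $N$ separately,
with $P=A/(Nc)+\frac1c\Z/\Z$. We have $\sqrt\lambda=2n\lambda$, and
$\sum_{c\le N^7}(n,c)/c=O(\tau(n)\log N)$, where $\tau$ is the divisor
function. So the sum of (\ref{count}) over $A$ and $c$ is
$$O\Bigl(n\lambda\log N\Bigl(\frac Q{N^2}\sum_am_a^2
+\frac{\tau(n)\sqrt Q}{N}\sum_am_a\Bigr)\Bigr).$$

Each of these three totals is $O(n\lambda N^{-\eps/3})$. As
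$n/\varphi(n)=O(\log N)$, the blocked part of $I$ has measure less than
$\varphi(n)\lambda/2$ for large $N$. Hence for some $b$, at least half of
$I_b^+$ and at least half of $I_b^-$ are unblocked. By Step 1 there are two
\emph{distinct} values $\psi^+,\psi^-$ such that
$$\psi(x+iy)=\psi^\pm\quad\text{for all unblocked }x\in I_b^\pm
\text{ and all }y\ge y_0.$$

\medskip\noindent\emph{Step 3: Both values are taken on large sets.}
The hyperbolic area $V$ of $Y$ satisfies $N^2/4\le V\le N^2$. Let
$\mathcal A_R$ be the operator on $L^2(Y)$ that averages over balls of radius
$R$ in the upper half plane. By Selberg's theorem \cite{Selberg}, the
Laplacian has spectrum in $[3/16,\infty)$ on the functions of mean zero. The
corresponding spherical functions are $O(\exp(-R/4))$ at distance $R$, and so
$\mathcal A_R$ has norm $O(\exp(-R/4))$ on the functions of mean zero.

Choose a sign. Let $S\subset Y$ be the set where $\psi=\psi^\pm$, with
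characteristic function $\chi$, and let $U=I_b^\pm+i[\lambda,2\lambda]$, a box
of area $1/2$. Define $R$ by $\cosh R=1+3\lambda/y_0$, so that
$\exp(-R/4)=O(N^{-3})$. The ball of radius $R$ about any point of $U$ has area
$6\pi\lambda/y_0$, and it contains the box $I_b^\pm+i[y_0,2y_0]$. By Step 2,
$\chi=1$ on a part of that box of area at least $\lambda/(4y_0)$. Hence
$\mathcal A_R\chi\ge1/(24\pi)$ on $U$.

If $z$ and $\gamma z$ both lie in $U$, then $|Cz+D|^2\le2$. So the map
$U\to Y$ has fibres of size $O(1/\lambda)=O(N^2)$. By the Cauchy--Schwarz
inequality,
$$\frac1{48\pi}\le\int_U\mathcal A_R\chi
\le\frac{\vol(S)}{2V}+O\bigl(N\cdot N^{-3}\sqrt V\bigr).$$
Thus $\vol(S)\ge V/100$ for large $N$. This holds for both signs, so the
complement of $S$ also has area at least $V/100$.

\medskip\noindent\emph{Step 4: The boundary is too short.}
Choose an absolute constant $R_0$ such that $\mathcal A_{R_0}$ has norm at most
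$1/2$ on the functions of mean zero. Then
$$\int_Y(1-\chi)\,\mathcal A_{R_0}\chi
\ge\frac12\vol(S)\Bigl(1-\frac{\vol(S)}V\Bigr)\ge\frac V{300}.$$
The integrand is at most $1$, and it vanishes at distance more than $R_0$ from
our geodesics, of which there are at most $\sum m_a^2$ in $Y$. The part of
$L_{b/k}$ with $1/(k^2Q)\le y\le Q$ has length $O(\log N)$. The rest lies in
$\SL_2(\Z)$-translates of $\{\im z\ge Q\}$, and the $R_0$-neighbourhood of all
such translates has area $O(V/Q)$ in $Y$. So the integral is
$O(N^{2-2\eps}\log N+V/Q)$, a contradiction for large $N$. \qed

\begin{cor}\label{indep}
Let $N$ be large in terms of $\eps$, and let $(m_a)$ be $\eps$-short. For
every prime $\ell$, the elements $\dia aT_n\xi$ with $a\in\Delta$ and
$1\le n\le m_a$ are linearly independent in $H_1(X,\F_\ell)$.
\end{cor}
\Proof We have $T_sT_n=T_{sn}+s\dia sT_{n/s}$, the last term being absent if
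$s\nmid n$. Together with (\ref{hecke}), this shows that
$\dia aT_n\xi-\dia a\Sigma_{s^2n}$ is an integral combination of elements
$$\dia{as^ij}\Sigma_k,\qquad 0\le i\le2,\quad jk\le s^2n,\quad k<s^2n.$$
Let $m'_{a'}$ be the maximum of $\lfloor s^2m_a/j\rfloor$ over all $(a,i,j)$
with $0\le i\le 2$ and $as^ij=a'$ in $\Delta$. Then
$\max m'_a\le s^2\max m_a$ and $\sum m'_a=O(s^2\log N\sum m_a)$. So $(m'_a)$ is
$(\eps/2)$-short for large $N$, and Theorem \ref{symbols} applies to all the
symbols that occur. Given a relation among the $\dia aT_n\xi$, take a
non-zero coefficient with $n$ maximal. It is also the coefficient of
$\dia a\Sigma_{s^2n}$ in the expanded relation, which is impossible. \qed

\section{The three bounds}

The two hypotheses of Corollary \ref{indep} lead to Theorems \ref{main} and
\ref{ramified} respectively. Theorem \ref{lower} is proved by a direct
construction.

\subsection{Case I: Bounded local degrees}

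Let $K$ be $F$-split, and let $\ord$ be the valuation of $F$ with
$\ord(\ell)=e$.

\begin{lemma}\label{counting}
Let $h\ge1$ and $L=16e^2qh$. Let $t_1,\dots,t_d$ be non-zero elements of the
maximal ideal of $F$. Suppose that for each $1\le j\le L$ there are
$c_{i,n}\in\Z_\ell$ with
$$\frac1j\sum_it_i^j+\sum_i\sum_{n>L}c_{i,n}\frac{t_i^n}n=0.$$
Then the number of $i$ for which $\ord(t_i)$ is minimal is divisible by
$\ell^h$. In particular, $d\ge\ell^h$.
\end{lemma}
\Proof Say $\ord(t_1)$ is minimal. Put $u_i=t_i/t_1$ and $M=eh$. For $n>L$ we
have $\ord(n)\le e\log_2n\le2e\sqrt n\le n/2$. Multiplying the given relation
by $j/t_1^j$, we obtain for $1\le j\le Mq$
$$\ord\Bigl(\sum_iu_i^j\Bigr)\ge\min_{n>L}\bigl(n-j-\ord(n)\bigr)
\ge L/2-Mq\ge M.$$
The polynomial $(Z^{q-1}-1)^M$ is monic with constant term $\pm1$, so $Z$ is
invertible modulo it. Hence there is a $P\in Z^M\Z[Z]$ of degree less than
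$Mq$ with
$$P\equiv1\pmod{(Z^{q-1}-1)^M}.$$
Modulo $\ell^h$, the value $P(u_i)$ is $1$ if $u_i$ is a unit and $0$ if it is
not. On the other hand $P$ has no constant term, so $\sum_iP(u_i)$ is an
integral combination of the power sums above, and is therefore $0$ modulo
$\ell^h$. \qed

We now prove Theorem \ref{main}. By Lemma \ref{local}, we may assume that $E$
has split multiplicative reduction at every $v|\ell$. Apply Lemma \ref{point}
to $G=E(K)_\tors$, taking for $w$ the number of roots of unity in $F$, so that
$w\le 2eq$. Let $h=\lfloor\log_2d\rfloor+1$ and $L=16e^2qh$.

Suppose that $N$ is large in terms of $\eps$ and that $L\le N^{1/2-\eps}$. By
Corollary \ref{indep}, the $\dia aT_n\xi$ with $a\in\Delta$ and $n\le L$ are
part of a basis of $H_1(X,\Z_\ell)$. For each $j\le L$ there is therefore a
$\Z_\ell$-valued linear form which takes the value $1$ on those with $n=j$ and
the value $0$ on the others. Applying these forms to Lemma \ref{relation}
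gives the hypothesis of Lemma \ref{counting}. Thus $d\ge\ell^h>d$, which is
absurd.

After renaming $\eps$, we conclude that $N\le C_\eps L^{2+\eps}$, and so
$$\#E(K)_\tors\le(2eq)^2\,C_\eps\,(16e^2qh)^{2+\eps}.$$
Since we may assume $\eps\le1/2$, this proves Theorem \ref{main}. \qed

\Rem The exponent $2$ arises only from the square root in hypothesis (i).
If Corollary \ref{indep} held for $\max m_a\le N^{1-\eps}$, the same proof
would give the exponent $1+\eps$.

\subsection{Case II: Bounded residue degrees}

Let $K$ be as in Theorem \ref{ramified}, and let $G$ be the prime-to-$\ell$
part of $E(K)_\tors$. By Lemma \ref{local} we may again assume split
multiplicative reduction above $\ell$. Lemma \ref{point} applies with $w=q-1$,
and it suffices to show that $2d>N^{1-\eps}$ when $N$ is large.

The Galois group of $\Q_\ell$ permutes the $t_i$ having a given value of
$a_i$. So for $a\in\Delta$ we may write
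$$\prod_{a_i=a}(1-t_iZ)=1+R_a(Z),\qquad R_a\in\ell Z\,\Z_\ell[Z].$$
Let $d_a$ be the number of factors, so that $\sum d_a=d$. Let $\ell^\nu$ be the
largest power of $\ell$ dividing all the $R_a$. Then
$$\sum_{n\ge1}\sum_{a_i=a}\frac{t_i^n}nZ^n=-\log(1+R_a)
\equiv-R_a+\frac{R_a^2}2\pmod{\ell^{\nu+1}}.$$
The right side is divisible by $\ell^\nu$ and has degree at most $2d_a$. Choose
$a$ such that $R=R_a/\ell^\nu$ is non-zero modulo $\ell$. For this $a$, the
right side divided by $\ell^\nu$ is congruent to $-R$ modulo $\ell$, unless
$\ell^\nu=2$, when it equals $R(R-1)$. It is non-zero modulo $\ell$ in both
cases, because $R(0)=0$.

Dividing the relation of Lemma \ref{relation} by $\ell^\nu$, we thus obtain a
non-trivial relation modulo $\ell$ among the $\dia aT_n\xi$ with $n\le2d_a$. By
Corollary \ref{indep}, $2d>N^{1-\eps}$. \qed

\subsection{Case III: Totally $\ell$-adic points}

To prove Theorem \ref{lower} we follow the Picard group method of
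Moret-Bailly \cite{MB}, keeping track of degrees. The curve $X_0(p)$ has good
reduction at $\ell$, and its genus satisfies $1\le g\le(p+1)/12$. We now use
$x(t)$ for the point $(\Gm/t^\Z,\mu_p)$ of $X_0(p)$. Let
$f_1(t)\,dt,\dots,f_g(t)\,dt$ be the expansions at $\infty$ of a basis of the
regular differentials over $\Z_\ell$, and put
$$\Lambda(u)=\Bigl(\int_0^{\ell^2u}f_j(t)\,dt\Bigr)_{1\le j\le g}
\qquad(u\in\Z_\ell).$$
The coordinates of $\Lambda$ are power series over $\Z_\ell$ whose coefficients
tend to zero. The vector $\Lambda(u)$ is the logarithm of the class
$x(\ell^2u)-\infty$. This class lies in the kernel of reduction of $J_0(p)$
modulo $\ell^2$, on which the logarithm is injective.

\begin{lemma}
The vectors $\Lambda'(u)$, for $u\in\Z_\ell$, span a $\Z_\ell$-module $M$
containing $\ell^{6g}\Z_\ell^g$.
\end{lemma}
\Proof If not, some differential $f(t)\,dt$ which is non-zero modulo $\ell$
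satisfies $\ell^2f(\ell^2u)\equiv0$ modulo $\ell^{6g+1}$ for all $u$. Its
reduction has $2g-2$ zeros. By Weierstrass preparation, $f$ is a unit times a
monic polynomial $P$ of degree $n\le2g-2$. The $n$-th finite difference of
$\ell^2P(\ell^2u)$ is $\ell^{2n+2}n!$, whose valuation is at most $3n+2<6g$.
This is a contradiction. \qed

By Nakayama's lemma, choose $u=(u_1,\dots,u_g)$ so that the $\Lambda'(u_i)$ are
a basis of $M$. Put $\Phi(z_1,\dots,z_g)=\sum\Lambda(z_i)$, and let $W$ be its
Jacobian matrix at $u$. Since $\ell^{6g}W^{-1}$ is integral,
$$\Phi(u+\ell^{6g+1}z)=\Phi(u)+\ell^{6g+1}W\bigl(z+\ell H(z)\bigr),$$
where $H$ is a vector of convergent integral power series. By Hensel's lemma,
$\Phi$ maps an open subset of $\Z_\ell^g$ homeomorphically onto
$$\mathcal B=\Phi(u)+r\Z_\ell^g,\qquad r=\ell^{12g+1}.$$

Consider the $r$-tuples $(y_1,\dots,y_r)\in\mathcal B^r$ with sum zero. Any
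$r-1$ of the entries may be chosen freely in $\mathcal B$. Taking inverse
images under $\Phi$, each tuple gives $D=gr$ elements $z_i\in\Z_\ell$ with
$\sum\Lambda(z_i)=0$. As $r\ge3$, the projection to any two entries is an open
map. So each condition $z_i=0$ or $z_i=z_j$ (with $i\ne j$) defines a closed,
nowhere dense set of tuples, and we may take the $z_i$ distinct and non-zero.
Then
$$\sum_{i=1}^Dx(\ell^2z_i)-D\cdot\infty$$
is the divisor of a function on $X_0(p)$ over $\Q_\ell$.

Approximate this function by one defined over $\Q$, regular away from
$\infty$, with a pole of order at most $D$. A close enough approximation has a
zero $x(t_i)$, with $t_i\in\Q_\ell$ near $\ell^2z_i$, for each $i$. It can have
no other zeros. So there is a point $x\in Y_0(p)(\overline\Q)$ of degree at most
$D$ whose conjugates all have the form $x(t)$ with $t\in\Q_\ell$.

Now let $Y_1(p)$ be the fine moduli curve of pairs $(E,P)$ with $P$ of order
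$p$. Its fibre over $w_px(t)=(\Gm/t^{p\Z},\dia t)$ consists of the points
$(\Gm/t^{p\Z},t^a)$, all defined over $\Q_\ell$. A point of $Y_1(p)$ above $w_px$
therefore generates a totally $\ell$-adic field, of degree at most
$$pD\le p^2\ell^{p+2}\le\ell^{2p}.$$
This proves Theorem \ref{lower}. \qed

\end{document}
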